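\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\scrF}{\mathscr{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\exc}{\mathrm{exc}}

\begin{document}
\begin{frontmatter}

\title{Noise Prevents Collapse and Caustics in the Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional Vlasov--Poisson system is studied in the presence of a
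random potential force, white in time and H\"older continuous in space.
Without noise, cold (monokinetic) initial data can form caustics or collapse
to a point in finite time. We prove that, if the H\"older exponent of the
noise is small, then for every noise intensity and both signs of the
interaction there is a unique global solution, which is a bounded function at
all positive times. Its spatial density belongs to $L^p$ for every finite $p$
and its force field is H\"older continuous. The proof rests on a hypoelliptic
smoothing estimate that the noise alone produces in a collisionless equation.
\end{abstract}

\begin{keyword}
stochastic Vlasov--Poisson system \sep no-blow-up \sep monokinetic data \sep
anomalous regularization
\MSC[2020] 35Q83 \sep 35R60 \sep 60H15 \sep 60H50
\end{keyword}
\end{frontmatter}

\section{Introduction}

This paper is about the Vlasov--Poisson system with a random external force,
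\begin{equation}\label{VP}
\frac{\partial f}{\partial t}+v\cdot\nabla_xf+E\cdot\nabla_vf
+\nabla_vf\circ\frac{\dd W}{\dd t}=0,\qquad f|_{t=0}=f_0,
\end{equation}
\[
E=K*\rho,\qquad \rho=\int f\,\dd v,\qquad K(x)=\pm\frac{x}{4\pi|x|^3},
\qquad x,v\in\R^3.
\]
The plus sign describes a plasma and the minus sign a self-gravitating system.
The noise $W(t,x)$ is the centred Gaussian vector field with covariance
$\min(t,s)\,\mathcal C(x-y)$, where
\begin{equation}\label{cov}
\mathcal C(z)=\int e^{il\cdot z}\,\frac{l\otimes l}{|l|^2}\,\mu(\dd l),\qquad
\mu(\dd l)=\sigma^2|l|^{-3-2\alpha}\1_{|l|\ge1}\,\dd l .
\end{equation}
It is a gradient, H\"older continuous in $x$ of every order below $\alpha$.
Thus (\ref{VP}) is the Liouville equation of a randomly fluctuating
Hamiltonian, with no collisions and no friction.

For $\sigma=0$, smooth compactly supported data give global smooth solutions
\cite{Pf,Sch,LP}. The situation is different for \emph{cold} data
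\begin{equation}\label{cold}
f_0(\dd x,\dd v)=\rho_0(x)\,\dd x\,\delta_{u_0(x)}(\dd v),
\end{equation}
which model particle beams and cold dark matter. Even for smooth $\rho_0$ and
$u_0$, trajectories may cross and form caustics \cite{Ze}, near which $\rho$
is not square integrable. Worse can happen. In the attractive case, a
homogeneous ball of unit mass, initially at rest, has a radius that solves
$R''=-1/(4\pi R^2)$, and all its mass reaches one point in finite time. For
measure solutions, concentration and non-uniqueness occur already in one
dimension \cite{MMZ}.

Our aim is to show that any amount of the noise (\ref{cov}) removes these
singularities. We assume that
\begin{equation}\label{H}
\parbox{0.84\textwidth}{$f_0$ is a compactly supported probability measure
and, for some $M,t_*>0$ and all $t\in[0,t_*]$, its image under
$(x,v)\mapsto x+tv$ has a density bounded by $M$.}
\end{equation}
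This holds for (\ref{cold}) when $\rho_0$ is a bounded, compactly supported
probability density and $u_0$ is Lipschitz. It also holds for finite mixtures
of such beams and for bounded densities with compact support.

\begin{theorem}\label{thm intro}
Let $\sigma\ne0$ and $0<\alpha\le1/20$, and assume (\ref{H}). For either sign
of $K$, equation (\ref{VP}) has a global solution adapted to $W$, pathwise
unique in the class of Definition \ref{def}. With probability one, $E$ is
bounded on $[0,T]\times\R^3$ for every $T$, and for all $t>0$
\[
f_t\in L^\infty(\R^6),\qquad \rho_t\in\bigcap_{1\le p<\infty}L^p(\R^3),\qquad
E_t\in\bigcap_{1\le p<\infty}W^{1,p}_{loc}(\R^3),
\]
with norms that are bounded on compact subsets of $(0,\infty)$.
\end{theorem}

In particular $E_t$ is H\"older continuous of every order less than one, and
neither caustics nor collapse occur at any time.

The mechanism is easiest to see in Fourier variables $(k,\eta)$, dual to
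$(x,v)$. When $E=0$, the mean spectrum $\E|\hat f|^2$ evolves like the law of
a Markov process. Free streaming moves $\eta$ with velocity $-k$, and the
noise makes $k$ jump at a rate proportional to $|\eta|^2$. Each effect speeds
up the other, and the process reaches infinity in finite time. As a result, in
a short time $h$ the equation erases oscillations on the scales $h^\theta$ in
$v$ and $h^{1+\theta}$ in $x$, where
\begin{equation}\label{theta}
\theta=\frac{1+2\alpha}{2-2\alpha}.
\end{equation}
A bounded force changes velocities by $O(h)$, which is negligible if
$\theta<1$. This remains true when the force depends on the noise, and so the
estimate applies to the nonlinear problem.

Fedrizzi and Flandoli \cite{FF}, following \cite{FGP}, proved that noise
prevents singularities in linear transport equations with a deterministic
drift; a linear kinetic version is in \cite{FFPV}. Their noise is constant in
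space. In (\ref{VP}) such a noise is removed by a change of frame, and the
collapse persists. One of the few nonlinear results recalled in \cite{FF} is
that of Delarue, Flandoli and Vincenzi \cite{DFV}: a space-dependent noise
prevents the collapse of finitely many point charges in the one-dimensional
Vlasov--Poisson system. Theorem \ref{thm intro} treats a continuum of
particles in the physical dimension. For smooth noise and smooth data, a local
theory is given in \cite{BP}. With a Fokker--Planck collision operator in
place of the noise, see \cite{Bo} for global smooth solutions and \cite{CS}
for measure data.

The noise (\ref{cov}) is of the type introduced by Kraichnan \cite{Kr} and
studied by Le Jan and Raimond \cite{LJR}. For first order equations, where it
acts on all the variables, it is known to restore uniqueness and to improve
regularity and integrability; see Coghi and Maurelli \cite{CM} and
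\cite{GGM,DGP,GLP}. A suitably chosen transport noise prevents blow-up with
high probability in the Navier--Stokes equations \cite{Ag}. In the kinetic
case the noise acts on $v$ and depends only on $x$, so that it smooths nothing
without free streaming. A phase-space cascade in this setting was predicted in
plasma physics \cite{Na}. We know of no earlier rigorous smoothing estimate
for it, and of no global well-posedness theorem for large cold data in the
collisionless three-dimensional system.

Several ideas are borrowed. Estimating a Fourier-weighted energy is the method
of \cite{CM,GGM}. The cross term $k\cdot\eta$ in our weight comes from
hypocoercivity \cite{Vi}. The passage from $L^1$ to $L^\infty$ follows Nash
\cite{Nash} and Moser \cite{Mo}. The bound on the field for large times adapts
Schaeffer's form \cite{Sch} of Pfaffelmoser's argument \cite{Pf}.

The bound $1/20$ is not meant to be sharp. The condition $\theta<1$ suggests
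$\alpha<1/4$ as the natural range, and we leave this open. We also do not
decide whether $\rho_t$ is bounded for all positive times, or what happens as
$\sigma\to0$.

The roughness of $W$ is essential. If $W$ is smooth then, as long as $E$ is
Lipschitz, $f_t$ is the image of $f_0$ under a volume-preserving flow, and a
cold datum remains a singular measure. In that case the Laplacian in the It\^o
form of (\ref{VP}) is exactly compensated by the stochastic term. For the
noise (\ref{cov}) the compensation fails and the dynamics is irreversible, in
contrast with \cite{FF}.

Section \ref{sec smooth} contains the linear smoothing estimates, Lemmas
\ref{lem duhamel} and \ref{lem ultra}. Solutions are defined and constructed
in Section \ref{sec exist}, and their uniqueness is proved in Section
\ref{sec uniq}. The Fourier weight on which all estimates depend is built in
the Appendix.

\section{Smoothing Results}\label{sec smooth}

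Throughout, $\sigma\ne0$, $0<\alpha\le1/20$, and the filtration $(\scrF_t)$
satisfies the usual conditions. We write $\|\cdot\|_p$ for Lebesgue norms and
$\langle\eta\rangle=(1+|\eta|^2)^{1/2}$. Constants never depend on the
approximation index $n$. With $\theta$ as in (\ref{theta}) and $D=3+6\theta$,
\begin{equation}\label{range}
\tfrac12<\theta\le\tfrac{11}{19}<\tfrac35,\qquad 6<D<6+\tfrac12 .
\end{equation}

Expanding separately the independent parts of $W$ with frequencies in
$m\le|l|<m+1$, we write $W=\sum_j\sigma_j(x)W^j_t$, with independent
$(\scrF_t)$-Brownian motions $W^j$. For $n\in\mathbb N\cup\{\infty\}$, let
$J_n$ be the set of indices belonging to the frequencies $|l|<n$. Then
$\sum_{j\in J_n}\sigma_j(x)\otimes\sigma_j(y)$ is given by (\ref{cov}), with
$z=x-y$ and with $\mu$ replaced by its restriction $\mu_n$ to $|l|<n$. At
$x=y$ it equals $2\nu_nI$, and $\nu_n\uparrow\nu:=\nu_\infty$. We study the
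linear It\^o equation
\begin{equation}\label{lin}
\dd\xi+(v\cdot\nabla_x\xi+\operatorname{div}_vg)\,\dd t
+\sum_{j\in J_n}\sigma_j\cdot\nabla_v\xi\,\dd W^j=\nu\Delta_v\xi\,\dd t
\end{equation}
in the sense of distributions. For $n=\infty$ and $g=E\xi$ it is the It\^o
form of (\ref{VP}).

Define $N=N(k,\eta)$ by $|k|^2N^{-2-2\theta}+|\eta|^2N^{-2\theta}=1$, with
$N(0,0)=0$. This function is smooth away from the origin and homogeneous of
degree one for the dilations $(k,\eta)\mapsto(r^{1+\theta}k,r^\theta\eta)$.
Moreover $|\eta|\le N^\theta$, and $\{N\le R\}$ has volume $CR^D$. The
generator of the process described in the Introduction is
\[
\calL u=-k\cdot\nabla_\eta u
+\int\big(u(k+l,\eta)-u(k,\eta)\big)\frac{(\eta\cdot l)^2}{|l|^2}\,\mu(\dd l).
\]
The next lemma, proved in the Appendix, provides a majorant for its survival
probability.

\begin{lemma}\label{lem Pi}
There is a $C^1$ function $\Pi_h(k,\eta)\ge0$ on $(0,2]\times\R^6$,
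nonincreasing in $h$ and tending to $1$ as $h\to0$, such that
\begin{gather*}
\partial_h\Pi_h\ge\calL\Pi_h,\qquad \Pi_h\le C(1+hN)^{-2-2\theta},\\
|\partial_h\Pi_h|+|k\cdot\nabla_\eta\Pi_h|\le CN\Pi_h,\qquad
\int\Pi_h(k+l,\eta)\,\mu(\dd l)\le C\Pi_h(k,\eta).
\end{gather*}
\end{lemma}

We shall need exponential weights in the velocity. For $|\lambda|\le1$, write
$\xi^\lambda=e^{\lambda\cdot v}\xi$ and $g^\lambda=e^{\lambda\cdot v}g$.

\begin{lemma}\label{lem duhamel}
Let $n\le\infty$, $0\le s<t\le s+1$, and let $\tau$ be a stopping time. Let
$\xi$ be an adapted, weakly continuous, measure-valued solution of (\ref{lin})
on $[s,t]$, with $g$ progressively measurable. Assume that the total
variations of $\xi^\lambda_r$ and $g^\lambda_r$ are almost surely bounded on
$[s,t]$, and bounded by a deterministic constant for $r<\tau$. Assume also
that
\begin{equation}\label{apriori}
\E\int_s^t\1_{r<\tau}\int\langle\eta\rangle^{-2/\theta}
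\big(|\hat\xi^\lambda_r|^2+|\hat g^\lambda_r|^2\big)\,\dd k\,\dd\eta\,\dd r
<\infty .
\end{equation}
Then
\begin{align}
\big(\E\1_{t<\tau}\|\xi^\lambda_t\|_2^2\big)^{1/2}
&\le C\Big(\E\1_{s<\tau}\int\Pi_{t-s}|\hat\xi^\lambda_s|^2\Big)^{1/2}
\nonumber\\
&\quad+C\int_s^t(t-r)^{-\theta}
\big(\E\1_{r<\tau}\|g^\lambda_r\|_2^2\big)^{1/2}\dd r .\label{duhamel}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1} (a single mode). Fix $(k,\eta)$ and put $\eta_r=\eta-rk$ and
$\omega_r=\lambda-i\eta_r$. The function
$\varphi_r=\exp(-ik\cdot x+\omega_r\cdot v)$ satisfies
$\partial_r\varphi_r+v\cdot\nabla_x\varphi_r=0$. We may use it as a test
function, by multiplying it by a cutoff $\chi(x/R^2,v/R)$ and letting
$R\to\infty$. Hence $Z_r=\hat\xi^\lambda_r(k,\eta_r)$ is a semimartingale. By
(\ref{cov}), the drift of $|Z_r|^2$ is
\begin{align*}
&2\nu\big(|\lambda|^2-|\eta_r|^2\big)|Z_r|^2
+2\operatorname{Re}\big(\bar Z_r\,\omega_r\cdot\hat g^\lambda_r(k,\eta_r)\big)\\
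&\qquad+\int\frac{(\eta_r\cdot l)^2+(\lambda\cdot l)^2}{|l|^2}\,
|\hat\xi^\lambda_r(k-l,\eta_r)|^2\,\mu_n(\dd l).
\end{align*}
The martingale part, stopped at $\tau$, has bounded integrands.

\textbf{Step 2} (summation). Fix $\varepsilon\in(0,1)$, put
$h=t-r+\varepsilon$, and let
\[
y(r)=\E\1_{r<\tau}\int\Pi_h|\hat\xi^\lambda_r|^2\,\dd k\,\dd\eta,\qquad
G(r)=\big(\E\1_{r<\tau}\|g^\lambda_r\|_2^2\big)^{1/2}.
\]
We may assume that the right-hand side of (\ref{duhamel}) is finite. Apply
It\^o's formula to $\Pi_h(k,\eta_r)|Z_r|^2$ up to $\tau$, take expectations,
discard the nonnegative contribution of the paths already stopped, and
integrate in $(k,\eta)$. The shear $(k,\eta)\mapsto(k,\eta_r)$ preserves
Lebesgue measure. All the integrals converge absolutely by (\ref{apriori}),
because Lemma \ref{lem Pi} and $2\theta>1$ give
\[
(1+|\eta|^2+N)\,\Pi_h\le C_\varepsilon(1+N)^{-2}
\le C_\varepsilon\langle\eta\rangle^{-2/\theta}.
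\]
In particular $y$ is bounded.

We have $\mu_n\le\mu$ and $\int(\eta\cdot l)^2|l|^{-2}\mu(\dd l)=2\nu|\eta|^2$.
Thus, after the change of variables $k\mapsto k+l$ in the jump term, the total
coefficient of $|\hat\xi_r^\lambda|^2$ is at most
\[
-\partial_h\Pi_h+\calL\Pi_h+2\nu\Pi_h+\int\Pi_h(k+l,\eta)\,\mu(\dd l)\le C\Pi_h .
\]
For the source term we use $(1+|\eta|)\Pi_h^{1/2}\le Ch^{-\theta}$ and the
Cauchy--Schwarz inequality. We obtain
\[
y(r')\le y(s)+C\int_s^{r'}\Big(y(r)+(t-r)^{-\theta}G(r)\,y(r)^{1/2}\Big)\dd r,
\qquad s\le r'\le t .
\]
Gronwall's lemma, in its form for $y^{1/2}$, bounds $y(t)^{1/2}$ by the
right-hand side of (\ref{duhamel}). Let $\varepsilon\to0$ and use Fatou's
lemma.
\end{proof}

For $n<\infty$, equation (\ref{lin}) has classical characteristics. Let
$F(t,x)$ be a progressively measurable force, bounded together with all its
derivatives in $x$. Let $\beta$ be a Brownian motion in $\R^3$ independent of
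$\scrF_\infty$, and consider
\begin{equation}\label{char}
\begin{gathered}
\dd X=V\,\dd t,\qquad \dd V=F(t,X)\,\dd t+\dd B,\\
\dd B=\sum_{j\in J_n}\sigma_j(X)\,\dd W^j+\sqrt{2(\nu-\nu_n)}\,\dd\beta .
\end{gathered}
\end{equation}
By L\'evy's theorem, $B$ is a Brownian motion with covariance $2\nu I$, for
every $n$. The coefficients are smooth and divergence free in phase space, and
the It\^o and Stratonovich forms agree. Hence (\ref{char}) generates a flow
$\Phi_{s,t}$ of volume-preserving diffeomorphisms \cite[Chapter 4]{Ku}. Let
$\E'$ be the conditional expectation given $\scrF_\infty$, and set
\[
P_{s,t}u=\E'\big[u\circ\Phi_{s,t}^{-1}\big].
\]
These operators are positive, preserve constants and integrals, contract every
$L^p$ norm, and satisfy $P_{r,t}P_{s,r}=P_{s,t}$. Jensen's inequality gives
$\psi(P_{s,t}u)\le P_{s,t}\psi(u)$ for convex $\psi$. By It\^o's formula,
$\xi_t=P_{s,t}u$ solves (\ref{lin}) with $g=F\xi$.

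\begin{lemma}\label{lem ultra}
For every $L>0$ there is $h_0>0$ with the following property. If $|F|\le L$,
$h\le h_0$, $q\ge1$, and $u\ge0$ is $\scrF_s$-measurable with values in
$L^1\cap L^\infty$, then
\[
\E\big[\|P_{s,s+h}u\|_\infty^q\,\big|\,\scrF_s\big]\le C_q\,h^{-Dq}\,\|u\|_1^q .
\]
The constants do not depend on $n$, $F$ or $s$.
\end{lemma}

\begin{proof}
Write $\E_s$ for the conditional expectation given $\scrF_s$.

\textbf{Step 1} (from $L^1$ to $L^2$). Apply Lemma \ref{lem duhamel} with
$\lambda=0$ and $\tau=\infty$ to $\xi_r=P_{s,r}u$, restricted to an arbitrary
event of $\scrF_s$ on which the norms of $u$ are bounded. We have
$\|g_r\|_2\le L\|u\|_2$. Splitting the Fourier integral at $N=R/h$ gives
\[
\E_s\|P_{s,s+h}u\|_2\le C(R/h)^{D/2}\|u\|_1
+C\big(R^{-1-\theta}+Lh^{1-\theta}\big)\|u\|_2 .
\]
Choose $R$ and $h_0$ so that the coefficient of $\|u\|_2$ is at most $2^{-D}$.
The variables $y_i=\E_s\|P_{s,s+2^{-i}h}u\|_2$ are bounded by $\|u\|_2$, and
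\[
y_{i-1}\le2^{-D}y_i+C(2^{-i}h)^{-D/2}\|u\|_1 .
\]
Iterating, we find
\begin{equation}\label{nash}
\E_s\|P_{s,s+h}u\|_2\le C_0h^{-D/2}\|u\|_1 .
\end{equation}

\textbf{Step 2} (higher moments). Divide $[s,s+h]$ into $m$ equal intervals.
By (\ref{nash}), during each of them the $L^2$ norm falls below
$2C_0(h/m)^{-D/2}\|u\|_1$ with conditional probability at least $1/2$. Since
this norm never increases, it exceeds that value at time $s+h$ with
probability at most $2^{-m}$. Hence
\begin{equation}\label{nashq}
\E_s\|P_{s,s+h}u\|_2^q\le C_qh^{-Dq/2}\|u\|_1^q .
\end{equation}

\textbf{Step 3} (from $L^2$ to $L^\infty$). For $p\ge1$ we have
$(P_{s,t}u)^p\le P_{s,t}(u^p)$. By (\ref{nashq}) applied to $u^p$,
\[
\E_s\|P_{s,s+h}u\|_{2p}^q\le\big(\E_s\|P_{s,s+h}(u^p)\|_2^q\big)^{1/p}
\le\big(C_qh^{-Dq/2}\big)^{1/p}\|u\|_p^q .
\]
Use this with $p=2^i$ on consecutive intervals of length $2^{-i-1}h$,
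$i\ge0$. The product of the constants converges to $C_q'h^{-Dq}$, and Fatou's
lemma concludes the proof.
\end{proof}

\section{Main Result of Existence of Regular Solutions}\label{sec exist}

For a path $f$ of probability measures on $\R^6$, with force field $E$, put
$\tilde\rho_t=\int e^{2|v|}f_t\,\dd v$ and
\[
\calN_{T,p}(f)=\sup_{0<t\le T}\Big\{\|E_t\|_\infty+\int e^{p|v|}\,\dd f_t
+t^{3/2+\delta}\|f_t\|_\infty+t^\delta\|\tilde\rho_t\|_p\Big\}.
\]
Norms of measures without a density are understood to be infinite.

\begin{definition}\label{def}
A regular solution of (\ref{VP}) is an adapted, narrowly continuous process
$(f_t)_{t\ge0}$ of probability measures on $\R^6$, with field $E=K*\rho$, such
that
\begin{enumerate}
\item for some $\delta\in(0,1/2)$, and all $T>0$ and $p\in[1,\infty)$, we have
$\calN_{T,p}(f)<\infty$ almost surely;
\item for every $\varphi\in C_0^\infty(\R^6)$, almost surely, for all $t$,
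\begin{align*}
\int\varphi\,\dd f_t=\int\varphi\,\dd f_0
&+\int_0^t\!\!\int\big(v\cdot\nabla_x\varphi+E_s\cdot\nabla_v\varphi
+\nu\Delta_v\varphi\big)\dd f_s\,\dd s\\
&+\sum_j\int_0^t\Big(\int\sigma_j\cdot\nabla_v\varphi\,\dd f_s\Big)\dd W^j_s .
\end{align*}
\end{enumerate}
\end{definition}

\begin{remark}
All terms in property 2 are well defined, because $E$ and $\sum_j|\sigma_j|^2$
are bounded. Property 1 and the Calder\'on--Zygmund inequality give the
regularity asserted in Theorem \ref{thm intro}. That theorem is therefore a
consequence of Theorems \ref{thm exist} and \ref{thm uniq} below.
\end{remark}

We approximate (\ref{VP}) as follows. Let $f_0^n$ and $K_n$ be the
convolutions of $f_0$ and $K$ with nonnegative radial mollifiers supported in
balls of radius $1/n$. The measures $f_0^n$ satisfy (\ref{H}) with the same
$M$ and $t_*$, and their supports are uniformly bounded. By Newton's theorem,
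$|K_n|\le|K|$ and $K_n=-\nabla U_n$ with $|U_n(x)|\le1/|x|$.

Let $(X_0,V_0)$ have law $f_0^n$ and be independent of $\beta$ and
$\scrF_\infty$. Solve (\ref{char}) with $F=E^n=K_n*\rho^n$, where $f^n_t$ is
the conditional law of $(X_t,V_t)$ given $W$ and $\rho^n_t$ is its spatial
density. This conditional McKean--Vlasov equation has Lipschitz coefficients,
so Picard iteration gives a unique solution (see \cite{KX}). We have
$f^n_t=P_{0,t}f^n_0$, and $t\mapsto\|E^n_t\|_\infty$ is continuous.

\begin{theorem}\label{thm exist}
Assume (\ref{H}). Then $f^n$ converges in probability, locally uniformly in
time for the narrow topology, to a regular solution of (\ref{VP}) adapted
to $W$.
\end{theorem}

\begin{proof}
By (\ref{range}) we can fix $\varepsilon>0$ with
$\delta:=D-6+7\varepsilon<1/2$. In the first three steps we show that, for
each $T$ and each $p\ge4$,
\begin{equation}\label{tight}
\text{the variables $\calN_{T,p}(f^n)$, defined with the field $E^n$, are
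tight.}
\end{equation}
The index $n$ is omitted in these steps. We use the elementary inequalities
\begin{equation}\label{elem}
\begin{gathered}
\|\tilde\rho\|_p^p\le C\|f\|_\infty^{p-1}\int e^{3p|v|}\,\dd f,\\
\big\||K|*\rho\big\|_\infty\le
C\min\big\{\|\rho\|_1+\|\rho\|_p,\ \|\rho\|_1^{1/3}\|\rho\|_\infty^{2/3}\big\}.
\end{gathered}
\end{equation}
In Steps 1 and 3 the paths of the particle are divided into regular and
exceptional ones, according to the size of $B$. This splits $f_s$ into
$f_s^{\reg}+f_s^{\exc}$, where
$\int\varphi\,\dd f_s^{\reg}=\E'[\1_{\reg}\,\varphi(X_s,V_s)]$, and similarly
for the densities.

\textbf{Step 1} (short times). Let $\tau_0$ be the first time at which
$\|E_s\|_\infty\ge L_0$, where $L_0$ will depend only on $M$. In this step we
replace the force in (\ref{char}) by $E_s\1_{s<\tau_0}$. This changes nothing
up to $\tau_0$, and it allows us to use Lemma \ref{lem ultra}. Let $t$ be a
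negative power of $2$, small in terms of constants independent of $n$.

Call a path regular if $\sup_{s\le2t}|B_s|\le t^{1/2-\varepsilon}$. For such a
path and $s\le2t$,
\begin{equation}\label{disp}
|V_s-V_0|\le2t^{1/2-\varepsilon},\qquad
|X_s-X_0-sV_0|\le4t^{3/2-\varepsilon}.
\end{equation}
Cover the support of $f_0^n$ with at most $Ct^{-6}$ disjoint boxes $Q_i$, of
side $t^{3/2}$ in $x$ and $t^{1/2}$ in $v$. Let $m_i$ be the mass of $Q_i$,
let $f^i_s=P_{0,s}(\1_{Q_i}f_0^n)$, and put $\ell=t^{-3/2-\delta}$. Outside an
event of probability at most $Ct$ we have
\begin{gather}
\|f^i_t\|_\infty\le t^{-D-\varepsilon}m_i\quad\text{for all }i,\label{ev1}\\
\|P_{t,2t}(f_t-\ell)_+\|_\infty\le t^{-D-\varepsilon}\|(f_t-\ell)_+\|_1,
\label{ev2}\\
\E'\Big[\1_{\exc}\sup_{s\le2t}e^{3p|V_s|}\Big]\le t^{8p}.\label{ev3}
\end{gather}
Indeed, (\ref{ev1}) and (\ref{ev2}) follow from Lemma \ref{lem ultra} with $q$
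large and Markov's inequality. The expectation of the left-hand side of
(\ref{ev3}) is at most $C\exp(-ct^{-2\varepsilon})$, since $B$ is a Brownian
motion.

Suppose that (\ref{ev1})--(\ref{ev3}) hold, and let $s\in[t,2t]$. The bound
(\ref{ev1}) persists at time $s$. By (\ref{disp}), a box $Q_i$ contributes to
$f^{\reg}_s(x,\cdot)$ only if all its points satisfy
$|x_0+sv_0-x|\le Ct^{3/2-\varepsilon}$. By (\ref{H}), the total mass of these
boxes is at most $CMt^{9/2-3\varepsilon}$. Each contribution is supported in a
ball of velocities of radius $Ct^{1/2-\varepsilon}$, and regular velocities
are bounded. Therefore
\begin{equation}\label{regbounds}
f_s^{\reg}\le Ct^{-D-\varepsilon+9/2-3\varepsilon}\le\ell,\qquad
\tilde\rho_s^{\,\reg}\le Ct^{-D+6-7\varepsilon}=Ct^{-\delta}.
\end{equation}
Summing (\ref{ev1}) gives $\|f_s\|_\infty\le t^{-7}$. Hence (\ref{elem}) and
(\ref{ev3}) yield
$\|\tilde\rho_s^{\,\exc}\|_p^p+\|\tilde\rho_s^{\,\exc}\|_1\le Ct$. It follows
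that
\[
\|\tilde\rho_s\|_p\le Ct^{-\delta},\qquad |K|*\rho_s^{\exc}\le1 .
\]
Next, $\|(f_t-\ell)_+\|_1\le\|f_t^{\exc}\|_1\le t^{8p}$. By Jensen's
inequality and (\ref{ev2}), $\|f_{2t}\|_\infty\le\ell+1$, and this bound
persists at later times.

It remains to estimate $|K|*\rho_s^{\reg}$ at a point $x$. The ball of radius
$t^{3/2-\varepsilon}$ around $x$ contributes at most
$Ct^{3/2-\varepsilon-\delta}\le1$, by (\ref{regbounds}). A ball of larger
radius $r$ has $\rho_s^{\reg}$-mass at most $CMr^3$, with $C$ absolute, by
(\ref{disp}) and (\ref{H}). So the dyadic annuli up to radius one contribute
at most $C_1M$, with $C_1$ absolute. The rest of space contributes at most
$1$. Thus $\|K_n*\rho_s\|_\infty\le C_1M+3$, and we choose $L_0=C_1M+4$.

Let $t_0$ be a small negative power of $2$, and sum the probabilities of
failure over the dyadic $t\le t_0$. Outside an event of probability $Ct_0$,
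continuity of the field forces $\tau_0>t_0$, so that the modification of the
force plays no role, and
\begin{equation}\label{short}
\|E_s\|_\infty\le L_0,\quad \|f_s\|_\infty\le Cs^{-3/2-\delta},\quad
\|\tilde\rho_s\|_p\le Cs^{-\delta}\qquad(0<s\le t_0).
\end{equation}
Let $\Gamma\in\scrF_{t_0}$ be the event on which (\ref{short}) holds. On
$\Gamma$ we have $\|f_s\|_\infty\le M_0:=Ct_0^{-3/2-\delta}$ for all
$s\ge t_0$. From now on, constants may depend on $t_0$ and $T$.

\textbf{Step 2} (energy). Let $\calK_t=\int|v|^2\dd f_t$. By It\^o's formula,
\[
\dd\Big(\calK_t+\iint U_n(x-y)\rho_t(x)\rho_t(y)\,\dd x\,\dd y\Big)
=6\nu\,\dd t+\dd\mathcal M_t ,
\]
where $\mathcal M$ is a martingale with
$\dd\langle\mathcal M\rangle_t\le C\calK_t\,\dd t$. The double integral is
bounded in absolute value by
$C\|\rho_t\|_{6/5}^2\le C\|f_t\|_\infty^{1/3}\calK_t^{1/2}$. Also
$\E[\1_\Gamma\calK_{t_0}]\le C$, because the field is bounded up to $t_0$ on
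$\Gamma$. The Burkholder--Davis--Gundy inequality then gives
\[
\E\Big[\1_\Gamma\sup_{t_0\le t\le T}\calK_t\Big]\le C .
\]
Fix $\calK_*$ so large that the part of $\Gamma$ where this supremum exceeds
$\calK_*$ has probability at most $t_0$.

\textbf{Step 3} (the field at later times). Let $L>L_0$ be large, and let
$\tau$ be the minimum of $T$ and the first time at which $\|E_t\|_\infty\ge L$.
Now call a path regular if $\sup_{t\le T}|B_t|\le L^{1/10}$. Before $\tau$ we
have $|V_t|\le CL+|B_t|$. By Markov's inequality, outside an event whose
probability tends to zero as $L\to\infty$, uniformly in $n$,
\[
\E'\Big[\1_{\exc}\sup_{t\le\tau}(1+|V_t|)^9\Big]\le1 .
\]
Fix a realization of $W$ in $\Gamma$ for which this holds and
$\sup_{[t_0,T]}\calK_t\le\calK_*$. The standard interpolation bound
$\|\rho\|_4^4\le C\|f\|_\infty^3\int|v|^9\dd f$ and (\ref{elem}) give
\begin{equation}\label{excfield}
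|K|*\rho_t^{\exc}\le C\qquad\text{on }[t_0,\tau].
\end{equation}

Put $b=L^{1/5}$ and $r=L^{2/5}$. Let $I\subset[t_0,\tau]$ be an interval of
length at most $b/(20L)$, with left endpoint $t$. On $I$, the velocity of
every regular path varies by at most $b/10$. Fix one regular path
$(\bar X,\bar V)$. We estimate
\[
4\pi\int_I|K|*\rho_s^{\reg}(\bar X_s)\,\dd s
=\E'\Big[\1_{\reg}\int_I\frac{\dd s}{|X_s-\bar X_s|^2}\Big].
\]
Let $u_s=\min(|V_s|,|V_s-\bar V_s|)$, so that $|u_s-u_t|\le b/5$. We divide
the integral into three parts.

(a) $u_t\le b$. Then $V_s$ lies within $2b$ of $0$ or of $\bar V_s$. These
particles have spatial density at most $CM_0b^3$ and mass at most one. By
(\ref{elem}) they contribute at most $Cb^2|I|$.

(b) $u_t>b$ and $|X_s-\bar X_s|\le ru_t^{-3}$. Then $b/2\le u_s\le CL$ and
$|X_s-\bar X_s|\le2ru_s^{-3}$. We use $f_s\le M_0$ and integrate first in $x$
and then in $v$. The contribution is at most $Cr|I|\log L$.

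(c) $u_t>b$ and $|X_s-\bar X_s|>ru_t^{-3}$. The component of $X_s-\bar X_s$
along $V_t-\bar V_t$ increases on $I$ at rate at least $|V_t-\bar V_t|/2$.
Hence, for each such path, the time integral is at most
\[
\frac{2}{|V_t-\bar V_t|}\int_\R\min\big(u_t^6r^{-2},y^{-2}\big)\dd y
=\frac{8u_t^3}{r|V_t-\bar V_t|}\le\frac{8|V_t|^2}{r}.
\]
The contribution is at most $8\calK_*/r$.

We sum over at most $CL/b$ intervals, and add (\ref{excfield}) and the bound
on $[0,t_0]$. This shows that every regular path satisfies
\[
\sup_{t\le\tau}|\bar V_t|\le C\Big(L^{1/10}+b^2+r\log L+\frac{L}{br}\Big)
\le CL^{2/5}\log L .
\]
Consequently $\rho_t^{\reg}\le C(L^{2/5}\log L)^3$. By (\ref{elem}) and
(\ref{excfield}),
\[
\|E_t\|_\infty\le CL^{4/5}\log^2L\qquad\text{on }[t_0,\tau].
\]
For large $L$ this is less than $L$. Therefore $\tau=T$, and the field is
bounded by $L$ on $[0,T]$.

Taking $t_0$ small and then $L$ large, we have proved that
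$\sup_{t\le T}\|E_t\|_\infty$ is tight. When this supremum is at most $L$, for
every $q$ we have
\[
\sup_{t\le T}\int e^{q|v|}\dd f_t\le
\E'\Big[\exp\Big(q\big(C+LT+\sup_{t\le T}|B_t|\big)\Big)\Big],
\]
and the expectation of the right-hand side is bounded independently of $n$.
Together with (\ref{elem}) and (\ref{short}), this proves (\ref{tight}).

\textbf{Step 4} (passage to the limit). Suppose that $|E^n|\le L$ on $[0,T]$.
Then, by (\ref{char}), the $1$-Wasserstein distance between $f^n_s$ and
$f^n_t$ is at most
\[
C\big(1+L+\E'\|B\|_{C^{1/3}[0,T]}\big)|t-s|^{1/3}.
\]
So the laws of $f^n$ are tight in the space of narrowly continuous paths.

Take two subsequences, $f^n$ and $f^m$. Consider them jointly with $(W^j)_j$
and with the variables in (\ref{tight}) for integer $T$ and $p$. After passing
to a further subsequence, Skorokhod's theorem lets us assume that all of these
converge almost surely.

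For each $t>0$, the densities $\rho_t^n$ converge narrowly and are bounded in
$L^1\cap L^4$. Since $|K_n|\le|K|\in L^{4/3}_{loc}$, the fields $E^n_t$
converge locally uniformly to the field of the limit, and they are bounded
uniformly in $t\le T$. The other terms of $\calN_{T,p}$ are lower
semicontinuous. Hence both limits have property 1 of Definition \ref{def}; the
values $p<4$ follow by interpolation.

The weak form of (\ref{lin}) passes to the limit. For the drift we use
dominated convergence. For the stochastic term, the integrands are bounded in
$\ell^2$ and converge in $\ell^2$, because $\sum_j|\sigma_j|^2$ converges
locally uniformly by Dini's theorem. The limits are thus two regular solutions
with the same initial datum. They are driven by the same Brownian motions with
respect to the filtration generated by all the limit processes. By Theorem
\ref{thm uniq} they coincide.

We now apply \cite[Lemma 1.1]{GK}: a sequence of random elements of a Polish
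space converges in probability if every pair of subsequences has a further
subsequence whose joint law converges to a law carried by the diagonal. So
$f^n$ converges in probability on the original space. Its limit is adapted to
$W$ and, by the same passage to the limit, is a regular solution.
\end{proof}

\section{Uniqueness of Regular Solutions}\label{sec uniq}

\begin{theorem}\label{thm uniq}
Two regular solutions with the same initial datum, defined on the same
filtered space and driven by the same noise, are indistinguishable.
\end{theorem}

\begin{proof}
\textbf{Step 1} (equation for the difference). Let $f^1,f^2$ be the two
solutions, and let $\delta<1/2$ be admissible for both. Choose $p\ge2$ so
large that $\vartheta=3/(2p)$ satisfies
$\frac34+\delta\le\frac54(1-\vartheta)$. Given $T$ and $\Lambda$, let
\[
\tau=T\wedge\inf\big\{t>0:\calN_{t,p}(f^1)+\calN_{t,p}(f^2)>\Lambda\big\}.
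\]
The probability that $\tau=T$ tends to one as $\Lambda\to\infty$. Constants
may now depend on $T$ and $\Lambda$. The difference $\xi=f^1-f^2$ solves
(\ref{lin}) with $n=\infty$, $\xi_0=0$, and
\[
g=E^1f^1-E^2f^2=E^1\xi+e\,f^2,\qquad e:=E^1-E^2 .
\]
Let $\lambda$ run over the six vectors $(\pm1,0,0)$, $(0,\pm1,0)$,
$(0,0,\pm1)$, and put $w(v)=\sum_\lambda e^{\lambda\cdot v}$. Then
$e^{|v|/2}\le w\le6e^{|v|}$. Define
\[
z(t)=\big(\E\1_{t<\tau}\|w\xi_t\|_2^2\big)^{1/2},\qquad
G(t)=\big(\E\1_{t<\tau}\|wg_t\|_2^2\big)^{1/2}.
\]
It suffices to prove that $z=0$.

For $t<\tau$ we have $|\xi|+|g|\le C(f^1+f^2)$ and
$\|wf^i\|_2^2\le C\|f^i\|_\infty\|\tilde\rho^i\|_1$. Hence
\begin{equation}\label{first}
z(t)+G(t)\le Ct^{-\gamma},\qquad \gamma=\tfrac34+\tfrac\delta2<1 .
\end{equation}
By Plancherel's theorem in $x$ alone, for every $\eta$ and $t<\tau$,
\[
\int\big(|\hat\xi_t^\lambda|^2+|\hat g_t^\lambda|^2\big)(k,\eta)\,\dd k
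\le C\|\tilde\rho^1_t+\tilde\rho^2_t\|_2^2\le Ct^{-2\delta}.
\]
Since $2\delta<1$ and $2/\theta>3$, condition (\ref{apriori}) holds down to
time zero. Lemma \ref{lem duhamel} therefore shows that, if $z(s)=0$, then
\begin{equation}\label{volterra}
z(t)\le C\int_s^t(t-r)^{-\theta}G(r)\,\dd r,\qquad s<t\le s+1 .
\end{equation}
In particular, (\ref{volterra}) holds with $s=0$.

\textbf{Step 2} (difference of the fields). The noise does not appear in the
continuity equation
$\partial_t\int\xi\,\dd v+\operatorname{div}_x\int v\,\xi\,\dd v=0$. Taking
Fourier transforms in $x$, and then using the Cauchy--Schwarz inequality in
$v$, we get
\begin{equation}\label{ampere}
\|e_t\|_2\le C\int_0^t\|w\xi_r\|_2\,\dd r,\qquad
\|\nabla e_t\|_2\le C\|w\xi_t\|_2 .
\end{equation}
Let $p'=p/(p-1)$. For $t<\tau$, the H\"older, Gagliardo--Nirenberg and Young
inequalities give
\begin{align*}
\|w\,e_tf^2_t\|_2
&\le C\|f^2_t\|_\infty^{1/2}\|\tilde\rho^2_t\|_p^{1/2}\|e_t\|_{2p'}
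\le Ct^{-3/4-\delta}\|e_t\|_2^{1-\vartheta}\|\nabla e_t\|_2^{\vartheta}\\
&\le C\big(t^{-5/4}\|e_t\|_2+\|\nabla e_t\|_2\big).
\end{align*}
The field $E^1$ is bounded before $\tau$. By (\ref{ampere}) and Minkowski's
inequality,
\begin{equation}\label{source}
G(t)\le Cz(t)+Ct^{-5/4}\int_0^tz(r)\,\dd r .
\end{equation}

\textbf{Step 3} (conclusion). Inserting (\ref{first}) into (\ref{volterra})
gives $z(t)\le Ct^{1-\theta-\gamma}\le Ct^{-3/5}$ for $t\le1$, by
(\ref{range}). So $Z(t)=\sup_{0<r\le t}r^{3/5}z(r)$ is finite. By
(\ref{source}), $G(r)\le CZ(t)\,r^{-17/20}$ for $r\le t$. A second use of
(\ref{volterra}) gives
\[
Z(t)\le Ct^{3/4-\theta}Z(t).
\]
Hence $z=0$ on some interval $[0,t_1]$ with $t_1>0$.

If $z=0$ on $[0,s]$ with $s\ge t_1$, then (\ref{volterra}) and (\ref{source})
give
\[
\sup_{[s,s+h]}z\le Ch^{1-\theta}\sup_{[s,s+h]}z\qquad(h\le1),
\]
with $C$ independent of $s$. After finitely many steps we obtain $z=0$ on
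$[0,T]$.
\end{proof}

\section{Appendix: Construction of the Fourier Weight}

This appendix contains the proof of Lemma \ref{lem Pi}. Put $a=2+2\theta$, and
write $\hat z=z/|z|$. Let $\calJ$ be the jump part of $\calL$ with the
restriction $|l|\ge1$ removed from $\mu$, and let
$\calL_0=-k\cdot\nabla_\eta+\calJ$. Since $2\alpha<1$, the integral near $l=0$
converges absolutely for $C^1$ functions. By (\ref{theta}),
$2\theta-2\alpha(1+\theta)=1$. Therefore $\calL_0$ raises by one the degree of
homogeneity for the dilations $(r^{1+\theta}k,r^\theta\eta)$.

\medskip
\begin{proof}[Proof of Lemma \ref{lem Pi}]
\textbf{Step 1} (a Riesz potential). For fixed $\eta$, $\calJ$ is a Fourier
multiplier in $k$. In the dual variable $z$, its symbol is
\[
-c|z|^{2\alpha}\int_{S^2}|\omega\cdot\hat z|^{2\alpha}(\omega\cdot\eta)^2\,\dd\omega
=-c'|z|^{2\alpha}\big(|\eta|^2+2\alpha(\eta\cdot\hat z)^2\big),\qquad c'>0 .
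\]
The Fourier transform of $|k|^{-2}$ is a positive multiple of $|z|^{-1}$. For
$b=2+2\alpha$, the transform of $|z|^{b-3}$ is $c_b|k|^{-b}$ with $c_b>0$. By
differentiating $|z|^{b-1}$ twice, we find that the transform of
$\hat z\otimes\hat z\,|z|^{b-3}$ is
$c_b|k|^{-b}(I-b\,\hat k\otimes\hat k)/(3-b)$. Hence
\begin{equation}\label{riesz}
\calJ|k|^{-2}\le-c\Big(1-\frac{2\alpha(1+2\alpha)}{1-2\alpha}\Big)
|\eta|^2|k|^{-2-2\alpha},
\end{equation}
and the factor in parentheses is positive.

\textbf{Step 2} (a homogeneous Lyapunov function). Let $\psi$ be a smooth
probability density supported in the unit ball of $\R^3$. For
$\varepsilon\in(0,1)$ define
\[
m=\varepsilon|\eta|^{(1+\theta)/\theta},\qquad
\Psi_\varepsilon(k,\eta)=\int|k-my|^{-2}\psi(y)\,\dd y,\qquad
U(k,\eta)=\frac{k\cdot\eta}{N^{3+4\theta}} .
\]
Both $\Psi_\varepsilon$ and $U$ are $C^1$ away from the origin and homogeneous
of degree $-a$. We estimate them on $\{N=1\}$, which is the Euclidean unit
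sphere. Put $\Theta=(|k|+m)^{-2}$. On the sphere,
$\Psi_\varepsilon\ge\Theta\ge1/4$ and $|U|\le1/2$.

Since $\calJ$ commutes with convolutions in $k$, (\ref{riesz}) gives
$\calJ\Psi_\varepsilon\le-c_1|\eta|^2\Theta$. We also have
$|\partial_m\Psi_\varepsilon|\le C(|k|+m)^{-3}$ and
$|\nabla_\eta m|\le C\varepsilon$. Thus
\[
\calL_0\Psi_\varepsilon\le\Theta\big(C_1\varepsilon-c_1|\eta|^2\big),
\]
with $c_1$ and $C_1$ independent of $\varepsilon$.

Next, on the sphere, $-k\cdot\nabla_\eta U=-|k|^2+O(|\eta|)$. Moreover
$|\calJ U|\le C|\eta|^2$ there, because $U$ is smooth near the sphere and
$|U|\le|k|^{-2}$ everywhere. Hence
\[
\calL_0U\le-\tfrac12+C_2|\eta|^2 .
\]

Fix $\kappa\in(0,1/4]$ with $\kappa C_2\le c_1/8$, and let
$\Psi=\Psi_\varepsilon+\kappa U$. On the sphere we have $\Psi\ge1/8$ and
\[
\calL_0\Psi\le\Theta\big(C_1\varepsilon-\tfrac12c_1|\eta|^2\big)-\tfrac12\kappa .
\]
The first term is positive only where $|\eta|^2\le2C_1\varepsilon/c_1$. For
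small $\varepsilon$ we have $|k|\ge1/2$ and $\Theta\le4$ at such points. So we
can fix $\varepsilon$ such that $\calL_0\Psi\le-\kappa/4$ on the whole sphere.
By homogeneity, $\Psi$ is comparable to $N^{-a}$ and
$\calL_0\Psi\le-cN\Psi$.

The operator $\calL_0-\calL$ involves only jumps with $|l|<1$. For large $N$
it satisfies
\[
|(\calL_0-\calL)\Psi|\le C|\eta|^2N^{-a-1-\theta}\le CN^{\theta-1}\Psi .
\]
Therefore there are $c_2>0$ and $N_0\ge1$ such that
\begin{equation}\label{lyap}
\calL\Psi\le-c_2N\Psi\qquad\text{on }\{N\ge N_0\}.
\end{equation}

\textbf{Step 3} (truncation). Let $\phi$ be smooth, concave and nondecreasing
on $[0,\infty)$, with $\phi(u)=u$ for $u\le1/2$ and $\phi(u)=1$ for $u\ge3/2$.
Define
\[
\Pi_h=\phi(u),\qquad u=Ah^{-a}\Psi,
\]
with $\Pi_h=1$ at the origin. Choose $A$ so large that $\phi'(u)\ne0$ implies
$hN\ge\max(2N_0,a/c_2)$. Where $\phi'(u)\ne0$, concavity and (\ref{lyap}) give
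\[
\calL\Pi_h\le\phi'(u)Ah^{-a}\calL\Psi\le-c_2N\phi'(u)\,u
\le-\frac ah\,\phi'(u)\,u=\partial_h\Pi_h .
\]
Where $\phi'(u)=0$, the function $\Pi_h$ takes its maximal value, so that
$\calL\Pi_h\le0=\partial_h\Pi_h$.

Clearly $\Pi_h$ is nonincreasing in $h$, tends to $1$ as $h\to0$, and is
comparable to $(1+hN)^{-a}$. The bounds on its derivatives follow from
$\phi'(u)u\le\phi(u)$, from $|k\cdot\nabla_\eta\Psi|\le CN\Psi$, and from the
fact that these derivatives vanish unless $hN\ge1$.

Finally, $\Pi_h$ is comparable to the minimum of $1$,
$h^{-a}|\eta|^{-a/\theta}$ and $h^{-a}|k|^{-2}$. The measure $\mu$ is finite,
and
\[
\int|k+l|^{-2}\mu(\dd l)\le C|k|^{-2},
\]
as one sees by treating separately the region $|k+l|<|k|/2$. This gives
$\int\Pi_h(k+l,\eta)\mu(\dd l)\le C\Pi_h(k,\eta)$.
\end{proof}

\end{document}
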